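\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\def\bP{{\mathbb P}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\cO{{\mathcal O}}
\def\cK{{\mathcal K}}
\def\cS{{\mathcal S}}
\def\cC{{\mathcal C}}
\def\fa{{\mathfrak a}}
\def\s{{\sigma}}
\def\pt{{\mathrm{pt}}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Mor}{Mor}
\newcommand{\gequ}{\geqslant}
\newcommand{\lequ}{\leqslant}
\newcommand{\ra}{\rightarrow}
\newcommand{\lra}{\longrightarrow}

\begin{document}

\title[A Brill--Noether theorem for homogeneous spaces]
{Quantum cohomology and a Brill--Noether theorem for homogeneous spaces}
\author{Claude}
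\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X=G/P$ be a rational homogeneous space of Picard number one.
We prove that a general curve of large genus $g$ has a nondegenerate
unobstructed map of degree $d$ to $X$ if and only if the expected
dimension of the space of such maps is at least $\dim\Aut(X)$. The same
criterion holds on every $G/P$, for degrees inside the stability cone
of the tangent bundle. The proof rests on Lagrange interpolation along
rational curves, which are supplied by the powers of the point class in
quantum cohomology. As an application, for fixed $k>r$, a general curve
of large genus carries a stable bundle of rank $r$ and degree $d$ with
$k$ independent sections whenever the Brill--Noether number is
nonnegative. For maximal orthogonal and Lagrangian Grassmannians we
construct unobstructed maps in every genus.
\end{abstract}

\maketitle

\section{Introduction}

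\noindent
Let $G$ be a complex simple group, $P$ a proper parabolic subgroup, and
$X=G/P$. Every map from $\bP^1$ to $X$ is unobstructed. For this reason
the structure constants of the quantum cohomology ring $QH^*(X)$ count
actual curves; for the maximal orthogonal Grassmannian they were
determined by Kresch and Tamvakis \cite{KT}. Once $\bP^1$ is replaced by
a curve $C$ of higher genus, a question arises which precedes any
counting: in which degrees are there well behaved maps $C\ra X$ at all?
When $X$ is a projective space and $C$ is general, Brill--Noether theory
gives the answer. In this paper we use the ring $QH^*(X)$ to obtain a
sharp answer for other homogeneous spaces.

Write $N$ for the dimension of $X$, $T$ for its tangent bundle, and set
$c_1=c_1(T)$. Let $\fa=H^0(X,T)$ be the Lie algebra of $\Aut(X)$. The
{\em degree} of a map $f:C\ra X$ is the class $d=f_*[C]\in H_2(X,\Z)$.
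We call $f$ {\em unobstructed} if $H^1(C,f^*T)=0$, and {\em
nondegenerate} if no nonzero vector field on $X$ vanishes on $f(C)$. At
an unobstructed map the scheme $\Mor_d(C,X)$ is smooth, of the expected
dimension $c_1\cdot d+(1-g)N$. If the map is also nondegenerate, then
$\fa$ injects into $H^0(C,f^*T)$, and therefore the {\em Brill--Noether
number}
\[
\rho(g,d)=c_1\cdot d+(1-g)N-\dim\fa
\]
is nonnegative. In large genus there is no other restriction.

\begin{thm}
\label{rankone}
Suppose that $X$ has Picard number one. There is an integer $g_0=g_0(X)$
such that, for all $g\gequ g_0$ and all $d$, a general curve of genus
$g$ has a nondegenerate unobstructed map of degree $d$ to $X$ if and
only if $\rho(g,d)\gequ 0$.
\end{thm}

\noindent
For $X=\bP^r$ we have $\rho(g,d)=g-(r+1)(g-d+r)$, and a map is
nondegenerate when its image spans $\bP^r$. The statement is then true
in all genera, by the theorems of Kempf \cite{Ke}, Kleiman and Laksov
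\cite{KL}, Griffiths and Harris \cite{GH}, and Gieseker \cite{Gi}.

If the Picard number is larger, further necessary conditions appear,
since $\chi(f^*(T/F))\gequ 0$ for any unobstructed $f$ and any subbundle
$F\subset T$. Let $\cS\subset H_2(X,\R)$ be the set of classes $\beta$
in the interior of the effective cone such that
\[
\frac{c_1(F)\cdot\beta}{\rk F}<\frac{c_1\cdot\beta}{N}
\]
for each of the finitely many homogeneous subbundles $0\neq F\subsetneq
T$. This {\em stability cone} is open and polyhedral. It contains
$c_1^{N-1}$, because $T$ is stable with respect to the anticanonical
polarization \cite{AB}. For a sequence of unobstructed maps with
$g\ra\infty$ and $\rho$ bounded, the conditions above force every limit
point of $d/g$ into the closure of $\cS$. Theorem \ref{rankone} is a
special case of the next result.

\begin{thm}
\label{general}
Let $X=G/P$ be arbitrary, and let $\cK\subset\cS\cup\{0\}$ be a closed
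cone. There is an integer $g_0=g_0(X,\cK)$ such that, for all $g\gequ
g_0$ and all integral $d\in\cK$, a general curve of genus $g$ has a
nondegenerate unobstructed map of degree $d$ to $X$ if and only if
$\rho(g,d)\gequ 0$.
\end{thm}

When $X$ is an ordinary Grassmannian, our construction also controls the
pullback of the universal quotient bundle. This settles the existence
problem of higher rank Brill--Noether theory in the following range.

\begin{thm}
\label{bundles}
Fix integers $k>r\gequ 1$. Let $C$ be a general curve of genus $g\gequ
g_0(r,k)$, and suppose that
\begin{equation}
\label{bn}
r^2(g-1)+1-k\bigl(k-d+r(g-1)\bigr)\gequ 0.
\end{equation}
Then there are a stable bundle $E$ of rank $r$ and degree $d$ on $C$ and
a $k$-dimensional space $V\subset H^0(E)$ generating $E$, such that the
Petri map
\[
V\otimes H^0(E^*\otimes K_C)\lra H^0(E\otimes E^*\otimes K_C)
\]
is injective.
\end{thm}

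For maximal isotropic Grassmannians, the maps can be written down
directly if we do not ask that they be nondegenerate, and no hypothesis
on the genus is needed.

\begin{thm}
\label{iso}
Let $X$ be $OG(n+1,2n+2)$ or $LG(n,2n)$, with $n\gequ 2$. For any
$g\gequ 0$ and any $d$ with $\rho(g,d)\gequ 0$, a general curve of genus
$g$ has an unobstructed map of degree $d$ to $X$.
\end{thm}

We should say what is not proved here. The constants $g_0$ are not made
explicit, and we do not treat degrees near the boundary of $\cS$. Some
bound on the genus is required in Theorem \ref{rankone}: on the four
dimensional quadric $\rho(0,3)=1$, but every rational cubic lies in a
$\bP^3$ and is degenerate. We also make no claim about obstructed maps.
These can exist when $\rho<0$, as is shown by Mukai's embedding
\cite{Mu} of a general curve of genus $7$ in $OG(5,10)$, for which
$d=12$ and $\rho=-9$.

Maps of {\em large degree} from a fixed curve to Grassmannians and
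orthogonal Grassmannians were studied in \cite{BDW} and \cite{CCH}. In
the direction of Theorem \ref{bundles}, the cases $k=r+1$ and
$(r,k)=(2,4)$ are treated in \cite{BBN} and \cite{GMN}. For arbitrary
$r$ and $k$ there are the existence theorems of Teixidor i Bigas
\cite{Te} and Mercat \cite{Me}, which do not reach the bound (\ref{bn})
in general.

Our method goes back to Sernesi \cite{Se}, who attached rational normal
curves in $\bP^r$ at $r+2$ points in order to raise the genus while
keeping $\rho$ fixed. The substitutes for these curves on $X$ are those
on which $T$ splits into equal summands. Such curves appear in the work
of Ran \cite{Ra} on interpolation, and are counted by the genus zero
Tevelev degrees of \cite{BP}. We produce them with the Perron--Frobenius
theorem, which was applied to $QH^*(X)$ by Rietsch \cite{Ri}, and with
the Grauert--M\"ulich argument, as used in \cite{LR}. The main new step
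is Proposition \ref{reduce}. It says that as long as $\rho\gequ N$, one
can attach enough of these curves to find two points whose
identification lowers $\rho$ by $N$ and creates no obstruction.

Section \ref{balanced} constructs the rational curves, and Section
\ref{interp} studies interpolation along them. The gluing procedure
occupies Section \ref{gluing}. Theorems \ref{rankone}--\ref{bundles} are
proved in Section \ref{proofs}, and Theorem \ref{iso} in Section
\ref{isosec}.

\section{Balanced curves and quantum cohomology}
\label{balanced}

\subsection{Basic facts}
For an effective class $\beta$, the scheme $\Mor_\beta(\bP^1,X)$ is
smooth of dimension $c_1\cdot\beta+N$. It is nonempty and irreducible
\cite{Th} \cite{KP}.

\begin{defn}
A map $h:\bP^1\ra X$ is a {\em balanced curve of slope} $a$ if it is not
constant and $h^*T\cong\cO(a)^{\oplus N}$. Its degree is then called a
{\em balanced class}.
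\end{defn}

\noindent
The slope of a balanced curve of degree $\beta$ equals
$c_1\cdot\beta/N$. It is at least $2$, because $dh:\cO(2)\ra h^*T$ is
nonzero. Being balanced is an open condition.

Let $\{\s_w\}$ be the Schubert basis of $H^*(X,\Z)$. Denote the dual
Schubert classes by $\s_w^\vee$ and the class of a point by $\pt$. In
$QH^*(X)$ we have
\begin{equation}
\label{fixed}
\gamma_1*\cdots*\gamma_k=\sum_{w,d}
\langle\gamma_1,\ldots,\gamma_k,\s_w^\vee\rangle_d\,q^d\s_w.
\end{equation}
Here, if the $\gamma_i$ are classes of subvarieties, the bracket counts
the maps $\bP^1\ra X$ of degree $d$ which send {\em fixed} general
points of $\bP^1$ into general translates of the corresponding
subvarieties \cite[Sect.\ 10]{FP}. In particular the structure constants
are nonnegative. We also need the theorem of Fulton and Woodward
\cite{FW} that $\s_u*\s_v$ is never zero.

\subsection{Powers of the point class}
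Form a directed graph $\Gamma$ whose vertices are the Schubert classes,
with an edge of degree $d$ from $\s_u$ to $\s_v$ whenever $q^d\s_v$
occurs in $\pt*\s_u$. The degree of a path is the sum of the degrees of
its edges.

\begin{lemma}
\label{paths}
{\em (a)} Each edge of $\Gamma$ lies on a directed cycle.

\noindent
{\em (b)} The degree of a nonempty closed path starting at $1$ is a
balanced class.
\end{lemma}

\begin{proof}
(a) Specialize $q$ to $1$, and let $s=\sum_w\s_w$. By the symmetry of
the three-point invariants, the coefficient of $\s_v$ in $s*\s_u$ is the
sum of all the coefficients of $\s_u*\s_v^\vee$, so it is positive. By
the Perron--Frobenius theorem, multiplication by $s$ has a simple
eigenvalue with positive left and right eigenvectors $(l_u)$ and
$(r_u)$. The nonzero nonnegative matrix $(m_{uv})$ of multiplication by
$\pt$ commutes with that of $s$. Hence $l$ and $r$ are eigenvectors for
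it too, with a common eigenvalue $\lambda>0$. We get
\[
\sum_v l_um_{uv}r_v=\lambda\, l_ur_u=\sum_v l_vm_{vu}r_u
\]
for all $u$. Thus the edges of $\Gamma$ can be given positive weights so
that the weight entering each vertex equals the weight leaving it. No
edge leaves the set of vertices accessible from a given one, so no edge
enters this set either. This proves (a).

(b) If the path has length $a$ and degree $\beta$, then $q^\beta$ occurs
in $\pt^{*a}$. Therefore $c_1\cdot\beta=aN$, and by (\ref{fixed}) the
evaluation map $\Mor_\beta(\bP^1,X)\ra X^{a+1}$ at $a+1$ general points
is dominant. Its source and target have the same dimension, so its
differential at a general $h$ is bijective. This means that
$h^*T(-a-1)$ has no cohomology, that is, $h^*T\cong\cO(a)^{\oplus N}$.
\end{proof}

\subsection{The cone of balanced classes}

\begin{lemma}
\label{gm}
Let $\beta\in\cS$ be integral. For general $h\in\Mor_\beta(\bP^1,X)$,
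each line bundle summand of $h^*T$ has degree at least
$c_1\cdot\beta/N-N$.
\end{lemma}

\begin{proof}
Let $M$ be the open set of maps with the generic splitting type. It is
enough to show that consecutive degrees in this splitting differ by at
most one. If not, there are an integer $b$ and a family of subbundles
$0\neq F_h\subsetneq h^*T$, for $h\in M$, such that the summands of
$F_h$ have degree $\gequ b+2$ and those of $h^*T/F_h$ have degree $\lequ
b$.

For $z\in\bP^1$ and $x\in X$, put $M_{z,x}=\{h\in M\,|\,h(z)=x\}$. Since
$M$ is a homogeneous fiber bundle over $X$ with this fiber, and $P$ is
connected, $M_{z,x}$ is smooth and irreducible. The map $h\mapsto
(F_h)_z$ from $M_{z,x}$ to a Grassmannian of $T_x$ has a differential
\[
H^0(h^*T(-z))\lra\Hom(F_h,h^*T/F_h)_z.
\]
Keep $h$ fixed and let $z$ vary. These differentials form a map of
bundles on $\bP^1$. Its source is the kernel of $H^0(h^*T)\otimes\cO\ra
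h^*T$, a sum of copies of $\cO(-1)$, while all summands of its target
have degree $\lequ -2$. So it vanishes.

It follows that $(F_h)_z$ depends only on $z$ and $h(z)$. By
reparametrization, it depends only on $h(z)$. Thus $F_h=h^*F$ for a
homogeneous subbundle $F$ of $T$. The slope of $F_h$ exceeds that of
$h^*T$, which contradicts $\beta\in\cS$.
\end{proof}

\begin{prop}
\label{cone}
The convex cone generated by the balanced classes contains $\cS$. In
particular, balanced curves exist, and their degrees generate a subgroup
$\Lambda$ of finite index in $H_2(X,\Z)$.
\end{prop}

\begin{proof}
We show that each sufficiently large integral $\beta\in\cS$ is within a
bounded distance of a balanced class. The closure of the convex cone in
question then contains the open set $\cS$, and hence so does the cone
itself.

Let $k=\lfloor c_1\cdot\beta/N\rfloor-N>0$ and take $h$ as in Lemma
\ref{gm}. Let $Z$ be a set of $k$ general points of $\bP^1$. Then
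$H^1(h^*T(-Z))=0$, and $e=h^0(h^*T(-Z))$ is at most $N(N+2)$. Choose $e$
further distinct points $z_j$ and covectors $\xi_j\in T^*_{h(z_j)}$ such
that the functionals $s\mapsto\xi_j(s(z_j))$ form a basis of
$H^0(h^*T(-Z))^*$. Let $H$ be a very ample class, and for each $j$
choose a hyperplane section through $h(z_j)$ with conormal vector
$\xi_j$ there.

Now $h$ is a transverse solution to the problem of sending $Z$ to $h(Z)$
and each $z_j$ to the chosen hyperplane section. Such a solution
persists under small translations of the conditions, and under small
motions of the points. By (\ref{fixed}), $q^\beta\pt$ occurs in
$\pt^{*k}*H^{*e}$. Hence $\pt^{*k}$ has a term $q^d\s_w$ with $\beta-d$
effective and $c_1\cdot(\beta-d)\lequ e$. This term gives a path of
degree $d$ from $1$ to $\s_w$ in $\Gamma$. By Lemma \ref{paths}(a) we
can return to $1$ along a path of bounded length, and Lemma
\ref{paths}(b) completes the proof.
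\end{proof}

\section{Interpolation along balanced curves}
\label{interp}

\subsection{Lagrange's formula}
Let $h$ be balanced of slope $a$, and write $h^*T=\cO(a)\otimes U$ for a
vector space $U$. We obtain isomorphisms $T_{h(z)}\ra T_{h(z')}$,
defined up to a scalar, which we call {\em transport} along $h$. After
choosing an affine coordinate on $\bP^1$ we identify each $T_{h(z)}$,
$z\in\C$, with $U$. A section $s$ of $h^*T$ becomes a $U$-valued
polynomial of degree at most $a$. For distinct $z_0,\ldots,z_a$ we then
have
\begin{equation}
\label{lagrange}
s(z)=\sum_{i=0}^a\ell_i(z)\,s(z_i),\qquad
\ell_i(z)=\prod_{j\neq i}\frac{z-z_j}{z_i-z_j},
\end{equation}
and the values $s(z_i)$ may be assigned freely.

Since $a\gequ 2$ and $X$ is homogeneous, there is a balanced curve
through any given point and a general second point. Likewise there is
one through any given point with a general tangent vector. It follows
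that any two points of $X$ are joined by a chain of two balanced curves.

\subsection{Frames}
A subset $Y\subset X$ is {\em closed under interpolation} if it contains
the image of every balanced curve $h$ such that $h^{-1}(Y)$ has more
elements than the slope of $h$. A finite subset of $X$ is a {\em frame}
if $X$ is the only set containing it which is closed under
interpolation. A family of subspaces $F_x\subset T_x$, $x\in X$, is {\em
parallel} if it is preserved by transport along all balanced curves.

\begin{prop}
\label{rigid}
{\em (a)} Frames exist.

\noindent
{\em (b)} Let $v$ be a set-theoretic section of $T$ whose pullback to
each balanced curve is regular. Then $v\in\fa$.

\noindent
{\em (c)} The only parallel families are $0$ and $T$.
\end{prop}

\begin{proof}
Let $h$ be balanced of slope $a$, and choose distinct points
$z_0,\ldots,z_a,z$ of $\C$. By (\ref{lagrange}) and the inverse function
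theorem, for $y$ near $h(z_0)$ and $t$ near $z_1$ there is a unique
balanced curve $h_{y,t}$ near $h$ with
\[
h_{y,t}(z_0)=y,\qquad h_{y,t}(t)=h(z_1),\qquad
h_{y,t}(z_i)=h(z_i)\quad(2\lequ i\lequ a).
\]
It depends holomorphically on $(y,t)$. Put $\mu(y,t)=h_{y,t}(z)$, and
call $h(z_1),\ldots,h(z_a)$ the {\em anchors} of $\mu$. By
(\ref{lagrange}), the differential of $\mu$ at $(h(z_0),z_1)$ is
\begin{equation}
\label{dmu}
(\dot y,\dot t)\longmapsto\ell_0(z)\,\dot y-\ell_1(z)\,h'(z_1)\,\dot t.
\end{equation}

Fix $y_0\in X$. We choose maps $\mu_1,\ldots,\mu_N$ of this kind in
succession, and set $y_j=\mu_j(y_{j-1},t_j)$, so that the function
$y_j(t_1,\ldots,t_j)$ has rank $j$ at the base point. Suppose that
$y_{j-1}$ has been constructed, and let $U'$ be the image of its
differential. Take $h$ with $h(z_0)$ equal to the base value of
$y_{j-1}$ and $h'(z_0)\notin U'$. If $z_1$ is close to $z_0$, then
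$h'(z_1)\notin U'$ as well. As $\ell_0(z)$ and $\ell_1(z)$ are nonzero,
(\ref{dmu}) shows that $y_j$ has rank $j$.

In the end $t_1,\ldots,t_N$ are holomorphic coordinates for the point
$y_N$ on a nonempty analytic open set $\Omega\subset X$. Let $\Sigma$
consist of $y_0$ and the anchors of all the $\mu_j$.

(a) Suppose that $Y\supset\Sigma$ is closed under interpolation. By
induction $Y$ contains every $y_j$, so $\Omega\subset Y$. Any point of
$X$ lies on a balanced curve which meets $\Omega$, necessarily in
infinitely many points. Hence $Y=X$, and $\Sigma$ is a frame.

(b) Applying (\ref{lagrange}) $N$ times expresses $v(y_N)$ as a linear
function of the values of $v$ on $\Sigma$, with coefficients holomorphic
in $t_1,\ldots,t_N$. So $v$ is holomorphic on $\Omega$. The same
argument works on each $G$-translate of $\Omega$, and these cover $X$.

(c) Let $F$ be parallel. The dimension $k$ of $F_x$ is constant. The
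space $F_{y_N}$ is obtained from $F_{y_0}$ by transport along a
holomorphically varying chain of curves. As in (b), we see that $F$ is a
holomorphic, hence algebraic, subbundle of $T$. Its pullback to a
balanced curve of slope $a$ is $\cO(a)^{\oplus k}$. Thus
$c_1(F)-(k/N)c_1$ vanishes on $\Lambda$, and is zero by Proposition
\ref{cone}. Since $T$ is stable \cite{AB}, we must have $k=0$ or $k=N$.
\end{proof}

\section{Gluing}
\label{gluing}

\subsection{Glued curves}
By a {\em glued curve} we mean a connected seminormal projective curve.
Such a curve $C$ is obtained from a disjoint union of smooth curves by
identifying finitely many points, with any number of branches allowed
at a point. For $f:C\ra X$, a section of $f^*T$ is a section on the
normalization which takes equal values at identified points. The genus
of $C$ is $g=1-\chi(\cO_C)$. Unobstructed and nondegenerate maps are
defined as before, and an unobstructed map of degree $d$ satisfies
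\begin{equation}
\label{rr}
h^0(C,f^*T)=\rho(g,d)+\dim\fa.
\end{equation}

Suppose that $h:\bP^1\ra X$ sends distinct points $z_1,\ldots,z_k$ to
$f(p_1),\ldots,f(p_k)$, where $k\gequ 1$ and $p_i\in C$. Identifying
each $z_i$ with $p_i$ gives a map $f':C'\ra X$ of genus $g+k-1$. We say
that $f'$ is obtained by {\em attaching} $h$ at $k$ points. The exact
sequence
\[
0\lra h^*T(-z_1-\cdots-z_k)\lra f'^*T\lra f^*T\lra 0
\]
yields the next lemma.

\begin{lemma}
\label{attach}
If $f$ is unobstructed and each summand of $h^*T$ has degree at least
$k-1$, then $f'$ is unobstructed. If $h$ is balanced of slope $k-1$,
then restriction $H^0(C',f'^*T)\ra H^0(C,f^*T)$ is bijective.
\end{lemma}

\begin{lemma}
\label{smooth}
If some glued curve of genus $g$ has an unobstructed map of degree $d$
to $X$, then so does a general smooth curve of genus $g$. The same holds
for nondegenerate unobstructed maps.
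\end{lemma}

\begin{proof}
Replace each point with three or more branches by a copy of $\bP^1$
which meets every branch in a node and is contracted by the map. This
changes neither the genus nor the cohomology of $f^*T$, so we may assume
that $C$ is nodal. Since $H^1(f^*T)=0$, the relative scheme of morphisms
to $X$ over any deformation of $C$ is smooth at $f$ \cite[II.1.7]{Ko}.
Hence $f$ extends to the nearby fibers of a smoothing of $C$. The
vanishing of $H^1$ and the injectivity of $\fa\ra H^0(f^*T)$ persist.
Repeat the argument for a versal deformation of one of the smooth
fibers, and use the irreducibility of the moduli space of curves.
\end{proof}

\subsection{Lowering the Brill--Noether number}
An {\em extension} of $f:C\ra X$ is a map obtained from $f$ in finitely
many steps, each of which attaches a balanced curve of some slope $a$ at
exactly $a+1$ points. Extensions leave $\rho$ unchanged. Finitely many
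extensions of $f$ are always contained in a single one, namely their
union along $C$.

\begin{prop}
\label{reduce}
Let $f:C\ra X$ be an unobstructed map from a glued curve, of genus $g$
and degree $d$, whose image contains a frame.

\noindent
{\em (a)} The map $f$ is nondegenerate.

\noindent
{\em (b)} Suppose that $\rho(g,d)\gequ N$. Then there are an extension
$f':C'\ra X$ and points $p\neq p'$ of $C'$ with $f'(p)=f'(p')$, such
that the map obtained by identifying $p$ with $p'$ is unobstructed. Its
Brill--Noether number is $\rho(g,d)-N$.
\end{prop}

\begin{proof}
The zero set of a vector field is closed under interpolation, by
(\ref{lagrange}). This gives (a).

For (b), put $W=H^0(C,f^*T)$. By Lemma \ref{attach}, each $w\in W$
extends uniquely to a section over any extension $f':C'\ra X$. So a
point $p\in C'$ with $f'(p)=x$ determines a linear map $W\ra T_x$, given
by evaluation at $p$. Let
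\[
\Phi_x\subset\Hom(W,T_x)
\]
be the set of all maps which arise in this way, as $f'$ and $p$ vary. We
shall compute the differences of elements of $\Phi_x$.

Let $h$ be balanced of slope $a$, let $z_0,\ldots,z_a$ be distinct, and
let $\varphi_i\in\Phi_{h(z_i)}$. We can realize all the $\varphi_i$ by
points of one extension, and attach $h$ at these points. By
(\ref{lagrange}), we find that
\begin{equation}
\label{rule}
\sum_{i=0}^a\ell_i(z)\,\varphi_i\in\Phi_{h(z)}\qquad\text{for all }z.
\end{equation}
In particular, the set of $x$ with $\Phi_x\neq\emptyset$ is closed under
interpolation. It contains $f(C)$, so it is all of $X$.

Consequently any balanced curve $h$ can be attached to some extension.
Doing so gives a section $s$ of $\Hom(W,h^*T)$ with
$s(z)\in\Phi_{h(z)}$ for all $z$. Set
\[
D(z)=\Phi_{h(z)}-s(z)\subset\Hom(W,U).
\]
Each $D(z)$ contains $0$, and (\ref{rule}) says that
$\sum_i\ell_i(z)D(z_i)\subset D(z)$. Fix $z\neq z_0$. As $a\gequ 2$, the
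number $\ell_0(z)$ takes every nonzero value when $z_1,\ldots,z_a$ vary.
Therefore $tD(z_0)\subset D(z)$ for all $t\in\C$. It follows that the
sets $D(z)$ all coincide, and are closed under scalar multiplication.
Using two terms of the sum, we see that they are closed under addition.

We have shown that each $\Phi_x$ is an affine subspace of $\Hom(W,T_x)$,
and that the vector spaces $D_x=\Phi_x-\Phi_x$ are preserved by
transport along balanced curves.

Fix $x\in X$, and consider the group of automorphisms of $T_x$ given by
transport around closed chains of balanced curves. A subspace invariant
under this group extends to a parallel family. By Proposition
\ref{rigid}(c) the group acts irreducibly, so it spans $\End(T_x)$, by
Burnside's theorem. Hence $D_x$ is stable under composition with every
endomorphism of $T_x$. This forces
\begin{equation}
\label{Dx}
D_x=\Hom(W/W_0,T_x),
\end{equation}
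where $W_0$ is the intersection of the kernels of the maps in $D_x$. By
transport, $W_0$ does not depend on $x$.

Let $w\in W_0$. The vector $v(x)=\varphi(w)$ is the same for all
$\varphi\in\Phi_x$. On a balanced curve $h$ we have $v(h(z))=s(z)(w)$,
which is regular in $z$. Proposition \ref{rigid}(b) now gives $v\in\fa$.
Taking for $\varphi$ the evaluations at the points of $C$, we get
$w=f^*v$. Thus $\dim W_0\lequ\dim\fa$, and (\ref{rr}) implies
\[
\dim W/W_0\gequ\rho(g,d)\gequ N.
\]

By (\ref{Dx}), there are $\varphi,\varphi'\in\Phi_x$ whose difference is
surjective. Realize them by points $p$ and $p'$ of one extension
$f':C'\ra X$. Let $f'':C''\ra X$ be the result of identifying $p$ with
$p'$. In the exact sequence
\[
W\xrightarrow{\ \varphi-\varphi'\ }T_x\lra H^1(C'',f''^*T)\lra
H^1(C',f'^*T)=0
\]
the first map is onto, so $f''$ is unobstructed. The identification
raises the genus by one and preserves the degree, and hence lowers
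$\rho$ by $N$.
\end{proof}

\section{The Brill--Noether theorems}
\label{proofs}

\subsection{Maps of prescribed genus and degree}
Recall that $\Lambda$ is the group generated by the balanced classes.

\begin{prop}
\label{build}
Let $\cK\subset\cS\cup\{0\}$ be a closed cone, and let $f_0:C_0\ra X$ be
an unobstructed map of degree $d_0$ from a smooth connected curve. For
all sufficiently large $g$, and all $d\in\cK\cap(d_0+\Lambda)$ with
$\rho(g,d)\gequ 0$, there is a nondegenerate unobstructed map of degree
$d$ from a glued curve of genus $g$, whose normalization consists of
$f_0$ and balanced curves.
\end{prop}

\begin{proof}
By Proposition \ref{cone} and compactness, there are balanced curves
$h_1,\ldots,h_m$ whose degrees $\beta_1,\ldots,\beta_m$ generate the
group $\Lambda$, and span a convex cone $\cC$ which contains
$\cK\smallsetminus\{0\}$ in its interior. Let $a_j$ be the slope of
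$h_j$.

Any two points of $X$ are joined by a chain of balanced curves. We can
therefore attach balanced curves to $f_0$, each at a single point, until
the image contains a frame and all the $h_j$ occur as components. The
resulting map is unobstructed, by Lemma \ref{attach}. It is
nondegenerate by Proposition \ref{reduce}(a), so its Brill--Noether
number is nonnegative. Apply Proposition \ref{reduce}(b) as often as
possible. We arrive at a nondegenerate unobstructed map $f_1$, whose
genus $g_1$ and degree $d_1\in d_0+\Lambda$ satisfy
\[
0\lequ\rho(g_1,d_1)<N.
\]
Up to this point nothing depends on $g$ or $d$.

Now let $g\gequ g_1$ be large and let $d$ be as in the statement. As
$c_1\cdot d\gequ N(g-1)$, the class $d\in\cK$ is far from the boundary
of $\cC$. The semigroup generated by the $\beta_j$ contains all points
of $\Lambda$ in some translate of $\cC$. Hence
\[
d-d_1=\beta_{j_1}+\cdots+\beta_{j_t}
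\]
for suitable indices $j_i$. With $A=a_{j_1}+\cdots+a_{j_t}$ we have
\[
N\bigl(A-(g-g_1)\bigr)=\rho(g,d)-\rho(g_1,d_1)>-N,
\]
so that $0\lequ g-g_1\lequ A$. Write $g-g_1=k_1+\cdots+k_t$ with $0\lequ
k_i\lequ a_{j_i}$. For each $i$, take a new copy of $h_{j_i}$ and attach
it at $k_i+1$ points to the copy which is already present in $f_1$. The
result has genus $g$ and degree $d$. It is unobstructed by Lemma
\ref{attach}, and nondegenerate because it contains $f_1$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{rankone} and \ref{general}]
The necessity of $\rho(g,d)\gequ 0$ was explained in the Introduction.
Each of the finitely many cosets of $\Lambda$ in $H_2(X,\Z)$ contains an
effective class, and hence the degree of a map $f_0:\bP^1\ra X$. Such a
map is unobstructed. Theorem \ref{general} follows on applying
Proposition \ref{build} to these maps and using Lemma \ref{smooth}. If
the Picard number is one, then $\cS$ is the positive ray, and we take
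$\cK$ to be its closure.
\end{proof}

\subsection{Stable bundles}

\begin{proof}[Proof of Theorem \ref{bundles}]
Let $V$ be a vector space of dimension $k$, and let $X$ be the
Grassmannian of its $r$-dimensional quotients, with universal sequence
\[
0\lra S\lra V\otimes\cO\lra Q\lra 0.
\]
We have $T=S^*\otimes Q$ and $\rho(g,d)=kd+(1-g)r(k-r)-(k^2-1)$, which
equals the left hand side of (\ref{bn}). On a balanced curve all
summands of $Q$ have the same degree, so the pullback of $Q$ is
semistable.

Fix a curve $C_0$ of genus two. In each coset of $\Lambda$ choose a
large degree $d_0$, and a stable bundle $E_0$ of rank $r$ and degree
$d_0$ on $C_0$. Then $H^1(E_0)=0$, and $E_0$ is generated by $k$ general
sections, since $k>r$. We obtain a map $f_0:C_0\ra X$ with
$f_0^*Q=E_0$. It is unobstructed, because $f_0^*T$ is a quotient of
$V^*\otimes E_0$. Apply Proposition \ref{build} to $f_0$, and pass to
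the nodal model as in Lemma \ref{smooth}. This gives a map $f:C\ra X$ of
genus $g$ and degree $d$. Let $C_i$ be the components of the
normalization of $C$. The pullback $E_i$ of $E=f^*Q$ to $C_i$ is
semistable for all $i$, and is stable for $i=0$.

We claim that the pullback of $Q$ is stable on the general fiber of a
one-parameter smoothing of $f$. Suppose not. After a base change, the
flat limit of a destabilizing subbundle is a subsheaf $F\subset E$, of
the same rank $s$ on each component, with $0<s<r$ and
$\chi(F)/s\gequ\chi(E)/r$. Let $F_i\subset E_i$ be the subbundle which
agrees generically with $F$, and let $\delta$ be the number of nodes.
Then $F$ has finite colength in the kernel of the map
\[
\bigoplus_iF_i\lra\bigoplus_{\text{nodes }p}E_p
\]
given by the differences of the values on the two branches. The image of
this map has length at least $s$ at each node. Therefore
\[
\frac{\chi(F)}{s}\lequ\sum_i\frac{\chi(F_i)}{s}-\delta
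<\sum_i\frac{\chi(E_i)}{r}-\delta=\frac{\chi(E)}{r},
\]
which is a contradiction.

Stability is an open condition. So a general curve $C$ of genus $g$ has
a nondegenerate unobstructed map $f$ of degree $d$ with $E=f^*Q$ stable.
If a nonzero $v\in V$ gave the zero section of $E$, then every traceless
endomorphism of $V$ with image $\C v$ would give a vector field
vanishing on $f(C)$. Hence $V\subset H^0(E)$. Finally, the kernel of the
Petri map is $H^0(f^*S\otimes E^*\otimes K_C)$, which is dual to
$H^1(f^*T)=0$.
\end{proof}

\section{Orthogonal and Lagrangian Grassmannians}
\label{isosec}

We now prove Theorem \ref{iso}. By Lemma \ref{attach}, attaching a line
at one point raises the degree by one and keeps a map unobstructed. In
view of Lemma \ref{smooth}, it is enough to find an unobstructed map of
degree {\em at most} $d$ from some glued curve of genus $g$. We write
$E$ for the dual of the tautological subbundle on $X$.

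\subsection{Curves of slope two}
Suppose that $X$ has a balanced curve $h$ of slope $2$ and degree $e$.
Attach to $h$ a further $\lfloor g/2\rfloor$ copies of itself, each at
three points. If $g$ is odd, attach one more copy at two points. We
obtain an unobstructed map of genus $g$ and degree
\begin{equation}
\label{gon}
e\,(\lceil g/2\rceil+1).
\end{equation}

On $LG(n,2n)$ we have $T=S^2E$. Splitting $\C^{2n}$ into $n$ symplectic
planes gives an embedding $(\bP^1)^n\subset LG$. On the diagonal, $E$
restricts to $\cO(1)^{\oplus n}$, so this curve is balanced of slope $2$
and degree $n$. The inequality $\rho(g,d)\gequ 0$ reads
\[
(n+1)d\gequ(g-1)n(n+1)/2+n(2n+1).
\]
It implies $d>n(g+3)/2-1$. Hence the integer $d$ is at least
(\ref{gon}).

Next let $m=n+1\gequ 3$ and $X=OG(m,2m)$. Here $T=\wedge^2E$, and $E$
has degree $2d$ on a curve of degree $d$. The inequality
$\rho(g,d)\gequ 0$ becomes
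\[
2(m-1)d\gequ(g-1)m(m-1)/2+m(2m-1),
\]
and implies
\begin{equation}
\label{ogbound}
d>\frac{m(g+3)}{4}+\frac12.
\end{equation}
On $OG(2,4)\cong\bP^1$ we have $E\cong\cO(1)^{\oplus 2}$. If $m$ is
even, the diagonal of $OG(2,4)^{m/2}\subset X$ is therefore balanced of
slope $2$ and degree $m/2$. By (\ref{ogbound}), $d$ again exceeds
(\ref{gon}).

\subsection{Curves of slope four}
It remains to treat $m=2b+1$, with $b\gequ 1$. The formula for the
square of the point class in \cite[\S 6.3]{KT} indicates what to expect.
It gives $\pt^{*2}=q^{m/2}$ for even $m$, whereas for odd $m$ it gives
$\pt^{*2}=\tau_nq^b$ and so $\pt^{*4}=q^m$.

Use the embedding $OG(3,6)\times OG(2,4)^{b-1}\subset X$, where
$OG(3,6)\cong\bP^3$. A pair of maps $u:\bP^1\ra\bP^3$ and
$\pi:\bP^1\ra\bP^1$, with $\pi$ used on each of the last $b-1$ factors,
gives a curve $(u,\pi)$ in $X$ of degree $\deg u+(b-1)\deg\pi$. The
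tangent bundle of $\bP^3$ has splitting type $(2,1,1)$ on a line,
$(3,3,2)$ on a smooth conic, and $(4,4,4)$ on a twisted cubic. Since it
equals $\wedge^2E$, the corresponding splitting types of $E$ are
$(0,1,1)$, $(1,1,2)$ and $(2,2,2)$.

Start with $h_0=(\nu,\mathrm{id})$, where $\nu$ is a twisted cubic. Its
degree is $b+2$. Three kinds of curves can be attached to it.
\begin{itemize}
\item[(i)] Let $u$ be a line which agrees with $\nu$ at two points of
$\bP^1$. Then $(u,\mathrm{id})$ has degree $b$, and the summands of $T$
on it have degree at least $1$.
\item[(ii)] Let $u$ be a smooth conic which agrees with $\nu$ at three
points. Then $(u,\mathrm{id})$ has degree $b+1$, and the summands of $T$
on it have degree at least $2$.
\item[(iii)] Let $\pi$ have degree two, and choose five points $z_i$
with distinct images under $\pi$. Any two quintuples in linearly general
position in $\bP^3$ are projectively equivalent, so there is a twisted
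cubic $u$ with $u(z_i)=\nu(\pi(z_i))$. Then $(u,\pi)$ is balanced of
slope $4$ and degree $m$, and it sends each $z_i$ to $h_0(\pi(z_i))$.
\end{itemize}

Write $g=4k+j$ with $0\lequ j\lequ 3$. Attach $k$ curves of type (iii)
to $h_0$, each at five points. If $j=1$, $2$ or $3$, attach in addition
one curve of type (i), (ii) or (iii), respectively, at $j+1$ points. By
Lemma \ref{attach} the result is unobstructed. It has genus $g$ and
degree $mk+e_j$, where
\[
(e_0,e_1,e_2,e_3)=(b+2,\ 2b+2,\ 2b+3,\ 3b+3).
\]
By (\ref{ogbound}), the integer $d-mk$ is strictly larger than
\[
\frac{3b}{2}+\frac54,\qquad 2b+\frac32,\qquad
\frac{5b}{2}+\frac74,\qquad 3b+2
\]
in these four cases. Each of these numbers is at least $e_j-1$, so
$d\gequ mk+e_j$. This finishes the proof of Theorem \ref{iso}. \qed

\end{document}
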